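\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Fillings of hyperbolic 4-manifolds that have Einstein metrics and arbitrary fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Closed Einstein 3-manifolds have constant curvature, so their fundamental groups are very special. We show that dimension 4 is different: every finitely presented group is the fundamental group of a closed Einstein 4-manifold with negative scalar curvature. The same then holds in all even dimensions from 8 on. The examples are obtained by closing up the cusps of finite covers of a right-angled hyperbolic 4-orbifold. Some cusps receive ordinary Dehn fillings. The others receive a simply-connected piece that contains Eguchi--Hanson metrics of both orientations.
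\end{abstract}

\maketitle

\section{Introduction}

Let $(X,g)$ be a closed Riemannian manifold. It is \emph{Einstein} if $\Ric(g)=\lambda g$ for a constant $\lambda$. The group $\pi_1X$ is finite if $\lambda>0$ and virtually abelian if $\lambda=0$. In this paper $\lambda<0$, and we scale so that $\lambda=-3$. It is an old question whether, in dimension 5 or more, the existence of an Einstein metric restricts the topology of $X$ at all (see \cite{Besse}). A basic part of the question, which also makes sense in dimension 4, is whether it restricts the fundamental group.

In dimension 3 an Einstein metric with $\lambda<0$ is hyperbolic. In dimension 4 the examples surveyed in \cite{And2,LeB} are the locally symmetric spaces, the K\"ahler--Einstein surfaces of Aubin and Yau, the Dehn fillings of Anderson \cite{And1} and Bamler \cite{Bam}, and the branched covers of Fine and Premoselli \cite{FPr}. Up to finite covers, each of these is K\"ahler or aspherical, and both conditions severely limit $\pi_1$. The recent constructions of Ozuch \cite{Oz2}, Chu and Stern \cite{CS}, and Li and Sun \cite{LS} have $\lambda>0$. As far as we know, not even $\Z$ was known to be the fundamental group of a closed Einstein 4-manifold, and in no dimension was it known whether all finitely presented groups occur. They do all occur for anti-self-dual 4-manifolds \cite{Taubes}, for symplectic 4-manifolds \cite{Gompf}, and for underlying spaces of hyperbolic orbifolds \cite{PP,FPa}.

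In this paper we prove that every finitely presented group is the fundamental group of a closed Einstein 4-manifold. The precise statement is Theorem~\ref{main}. Higher dimensions are treated in Example~\ref{higher}.

We start from the idea of Ivan\v si\'c, Ratcliffe and Tschantz \cite{IRT}. They close up the boundary components of covers of a 10-sided right-angled polyhedron, and choose the translations to be killed so that the fundamental group collapses. Their fillings are short, while the Einstein fillings of \cite{And1,Bam} are long and keep the manifold aspherical. To reconcile the two we use a translation that has to be avoided in \cite{IRT}, the square of the screw motion in a cusp with holonomy $\Z_2$. Filling along it creates four orbifold points. Once these are resolved, the \emph{whole} cusp group dies, however long the translation is.

The main difficulty is to resolve the four points and keep the metric Einstein. Biquard \cite{Biq1} found that an Eguchi--Hanson metric can be glued in only where the self-dual curvature has a kernel. He also found a second-order term with a definite sign \cite{Biq2}; see \cite{Oz1} for further obstructions. Brendle and Kapouleas \cite{BK} found that the interaction of Eguchi--Hanson metrics of opposite orientations, arranged as a checkerboard in a flat torus, is another obstruction. In our situation the kernel is present automatically, and the last two obstructions have opposite signs. They cancel when the size of the Eguchi--Hanson metrics is comparable to the cube of the distance between them. Since the orbifolds collapse, the gluing theorems of these papers do not apply, and we prove the estimates we need.

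The hyperbolic manifolds are constructed in \S\ref{covers} and the metrics in \S\S\ref{orbifold}--\ref{obstruction}. No step uses a computer.

\section{Some preliminary facts}\label{prelim}

Let $M$ be an oriented, complete, noncompact hyperbolic 4-manifold of finite volume. Removing disjoint horoball neighborhoods of the cusps leaves a compact manifold $\overline M$ with flat boundary. We use two types of boundary component, named as in \cite{IRT}.

A component of \emph{type A} is a 3-torus. We choose a primitive translation, its \emph{slope}, and attach $D^2\times T^2$ so that the slope bounds a disc.

The group of a component of \emph{type B} is generated by a lattice $L$ of horizontal translations and a screw motion $\gamma$ of angle $\pi$ about a vertical axis. We call $\gamma^2$ its slope. Fill the double cover, a 3-torus, along $\gamma^2$. Then $\gamma$ extends to $D^2\times T^2$ as $(z,w)\mapsto(-z,-w)$, and we attach the quotient, which has four singular points. They lift to the lattice $\frac12L$ in the \emph{core} $\{z=0\}$. Our $L$ will always be square, and we give the points of $\frac12L$ signs like a checkerboard.

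Let $Z$ be the closed orbifold obtained by filling all the components. Let $X$ be the manifold obtained by replacing a neighborhood of each singular point by the blow-up of $\C^2/\pm1$. Here the complex orientation is that of $Z$ at positive points and the opposite one at negative points. The following extends Proposition 2.2 of \cite{IRT}.

\begin{proposition}\label{vk}
The group $\pi_1X$ is the quotient of $\pi_1M$ by the normal closure of the slopes of type A and of the entire groups of the components of type B. Also, $\chi(X)\ge\chi(M)$.
\end{proposition}

\begin{proof}
The piece $(D^2\times T^2)/\pm1$ is the quotient of $D^2\times\R^2$ by a group generated by point reflections, so it is simply connected. It stays so when cones are replaced by their simply-connected blow-ups. Apply van Kampen's theorem. The attached pieces have Euler characteristic 0 or 6.
\end{proof}

A sequence $M_m$ of such manifolds, with slopes, is \emph{admissible} if for some constant $C_0$ and all $m$:
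\begin{enumerate}
\item the injectivity radius of $M_m$ is at least $1/C_0$ on $\overline M_m$, and $\partial\overline M_m$ has volume at most $C_0m$;
\item every slope has length between $m/C_0$ and $C_0m$;
\item every lattice $L$ is square, with side between $1/C_0$ and $C_0$.
\end{enumerate}
The number of components of type B is then bounded. We write $Z_m$ and $X_m$ for the fillings. Positive constants $c,C$ are independent of $m$, and $o(1)$ refers to $m\to\infty$. We put $\Delta=-\nabla^*\nabla$, and $\|v\|$ without a subscript is the $H^1$ norm.

\subsection*{The Einstein equation}
Put $E(g)=\Ric(g)+3g$. Given a background metric $g_0$, let $Y$ be the $g$-trace of the difference of the Levi-Civita connections of $g$ and $g_0$. DeTurck's operator $\Phi(g)=E(g)-\frac12\mathcal L_Yg$ has the expansion
\begin{equation}\label{expand}
2\Phi(g_0+h)=2E(g_0)+\cP h+E(g_0)*h+Q(h),\qquad \cP=\nabla^*\nabla-2\mathring R .
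\end{equation}
Here $Q(h)=h*\nabla^2h+\nabla h*\nabla h+\Rm*h*h$, and $*$ denotes contractions whose coefficients are smooth functions of $h$. We put $\cE(h)=\int\langle\cP h,h\rangle$. The Bianchi identity for $g$ says that
\begin{equation}\label{bianchi}
\nabla^*\nabla Y-\Ric(Y)=2\dv\Phi(g)-d\tr\Phi(g).
\end{equation}

Following \cite{Biq2}, we work with the bundle $\Lambda^+$ of self-dual forms. Let $\cR$ be the block of the curvature operator on $\Lambda^+$, normalized to be the identity for the unit sphere. In an orthonormal frame $\omega_1,\omega_2,\omega_3$ of $\Lambda^+$ the connection forms $A_i$ satisfy
\begin{equation}\label{structure}
dA_i+A_j\wedge A_k=c_0\Big(\sum_l\cR_{il}\,\omega_l+B_i\Big)
\end{equation}
for $(i,j,k)$ cyclic. The constant $c_0\neq0$ is universal, and the anti-self-dual forms $B_i$ represent the trace-free Ricci tensor. Regard $\cR$ as a matrix of functions and $A$ as a skew matrix of 1-forms. The Bianchi identity for this connection and the Weitzenb\"ock formula on $\Lambda^+\otimes\Lambda^+$ give
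\begin{equation}\label{weitz}
\Delta\cR+2[A,\nabla\cR]+[\dv A,\cR]+[A,[A,\cR]]+\mathcal Q(\cR)=\mathcal DB,
\end{equation}
where $\mathcal Q$ is a universal quadratic map and $\mathcal DB$ is a constant multiple of the self-dual part of $d_A(\star\, d_AB)$, with $\star$ the Hodge star.

\subsection*{The black hole}
The metric
\begin{equation}\label{bh}
U^{-1}dr^2+U\,d\theta^2+r^2|dw|^2,\qquad U=r^2-r^{-1},\quad r\ge1,\quad \theta\in\R/\tfrac{4\pi}3\Z,
\end{equation}
is a smooth metric on $\R^2\times\R^2$ with $E=0$; it is the model used in \cite{And1}. Its curvature operator is diagonal in these coordinates. The sectional curvature is $-1+r^{-3}$ on the $(r,\theta)$-plane and the $w$-plane, and $-1-\frac12r^{-3}$ on the other coordinate planes. So for either orientation these numbers are the eigenvalues of $\cR$, the second one twice. If $|z|$ is the distance to the core $r=1$, then $r=1+\frac34|z|^2+O(|z|^4)$, and the first eigenvalue is
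\begin{equation}\label{taylor}
-\tfrac94|z|^2+O(|z|^4).
\end{equation}
Evaluating \eqref{weitz} on the core gives
\begin{equation}\label{nine}
\mathcal Q\big(\mathrm{diag}(0,-\tfrac32,-\tfrac32)\big)_{11}=9 .
\end{equation}

\subsection*{The Eguchi--Hanson metric}
Let $x$ be the coordinate and $\delta$ the Euclidean metric on $\C^2$, and let $S$ be the exceptional sphere in the blow-up of $\C^2/\pm1$. The Eguchi--Hanson metric $g_a$ has K\"ahler potential $\varphi_a(s)$, where
\[
s=|x|^2,\qquad s\varphi_a'(s)=u:=\sqrt{s^2+a^4},\qquad \varphi_a=s-\frac{a^4}{2s}+O(a^8s^{-3}).
\]
Thus $g_a=\delta+a^4H+O(a^8|x|^{-8})$, where the coefficients of $H$ are harmonic and homogeneous of degree $-4$. The bundle $\Lambda^+$ has a parallel frame $\omega_i$, in which $\omega_1$ is a multiple of the K\"ahler form and $\omega_2,\omega_3$ restrict to zero on $S$. In particular $\cR=0$ and $\Ric=0$. A complex line through the origin has tangent planes of sectional curvature $4a^4u^{-3}$. Direct computation gives $\Delta u=8$ and $|\nabla u|^2\le4u$, hence
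\begin{equation}\label{barrier}
\Delta u^{-1/2}\le-u^{-3/2}.
\end{equation}
This implies Hardy's inequality $\int u^{-1}f^2\le\int|\nabla f|^2$ for compactly supported $f$.

The form $\Omega=a\,\partial_a\omega_1$ is closed and anti-self-dual, with $|\Omega|\le Ca^4u^{-2}$ and $\int_S\Omega=2\int_S\omega_1$. Identify trace-free symmetric tensors with $\Lambda^+\otimes\Lambda^-$. The tensors $o_j=\omega_j\otimes\Omega$ are divergence-free, and for compactly supported $v$
\begin{equation}\label{ehgap}
\cE(v)\ge c\int|\nabla v|^2-Ca^{-6}\sum_{j=1}^3\Big(\int\langle v,o_j\rangle\Big)^2 .
\end{equation}
Indeed, $\cP$ is $\nabla^*\nabla$ on traces and the Hodge Laplacian on each of the three copies of $\Lambda^-$ \cite[\S1]{Biq2}. So $\cE$ is nonnegative, and it is a compact perturbation of $\int|\nabla v|^2$. A null vector in the completion is a triple of decaying closed anti-self-dual forms. Such a form is harmonic, with leading term $|x|^{-2}$ times a constant form, and closedness forces that constant to vanish. It is therefore in $L^2$, and so it is a multiple of $\Omega$ \cite[\S2.3]{Biq2}. This proves \eqref{ehgap} for $a=1$, and the general case follows by scaling.

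\section{The 10-sided polyhedron, its covers and their cusps}\label{covers}

Let $W$ be the reflection group of the right-angled 10-sided polyhedron of \cite{RT,IRT}; see also \cite{Mar}. Its generators $r_{ij}$ are indexed by the two-element subsets of $\{0,\dots,4\}$, and two of them commute exactly when the subsets meet. There are five ideal vertices. The link of each is a cube, and its stabilizer is generated by the six $r_{ij}$ that omit one index. The Euler characteristic of $W$ is $1/16$.

In this section $\{i,j,k\}=\{0,1,2\}$. Put
\[
t=r_{34},\qquad y_i=r_{jk},\qquad x_i=r_{i3},\qquad x_i'=r_{i4}.
\]
The five cusp groups are the following products of infinite dihedral groups:
\[
G_i=\langle t,y_i\rangle\times\langle x_j,x_k'\rangle\times\langle x_k,x_j'\rangle,\qquad
G=\prod_i\langle x_i,y_i\rangle,\qquad G'=\prod_i\langle x_i',y_i\rangle .
\]
In $G_i$ we call the first factor vertical and the other two horizontal. Let $L_i$ be the square lattice generated by $(x_jx_k')^2$, $(x_kx_j')^2$ and $x_jx_k'x_kx_j'$.

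Let $\pi$ be a finitely presented group. As in \cite{Gompf}, write $\pi$ as the quotient of $\pi_1\Sigma$ by the normal closure of finitely many immersed closed curves in general position, where $\Sigma$ is a closed oriented surface of positive genus. After finger moves along suitable arcs, the curves form a connected 4-valent graph whose complementary regions are discs. Subdivide each edge into $m$ edges.

Let $V$ be the set of half-edges of the subdivided graph, and let $\bar v$ be the other half of the edge that contains $v$. Let $T_0$ rotate the half-edges at each vertex by one step. Let $T_1=T_2$ send each half-edge to the opposite one at the same vertex. These permutations commute. The cycles of $v\mapsto\overline{T_iv}$, which we call \emph{$i$-cycles}, trace the boundaries of the regions if $i=0$. If $i=1$ or $2$, they trace each curve once in each direction. Choose a function $\xi$ from edges to $\Z_2$ that equals 1 on exactly one edge of each curve.

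Define a right action of $W$ on the triples $(v,e,n)\in V\times\{\pm1\}^3\times\Z_2$ as follows, where $e^i$ is $e$ with the sign of $e_i$ changed:
\begin{align*}
(v,e,n)\,x_i&=(v,e^i,n), & (v,e,n)\,y_i&=(T_i^{e_i}v,e^i,n),\\
(v,e,n)\,x_i'&=(v,e^i,n+1), & (v,e,n)\,t&=(\bar v,-e,n+1+\xi(v)).
\end{align*}
These are involutions, the required pairs commute, and the action is transitive. Let $\Gamma$ be a point stabilizer and put $M_m=\mathbf H^4/\Gamma$. Gluing blocks along the mirrors of $t$ according to a combinatorial pattern is in the spirit of \cite{KM}.

\begin{proposition}\label{cusps}
The space $M_m$ is an orientable manifold with $\chi(M_m)=|V|$. Its cusps over $G_i$ correspond to the $i$-cycles and have horizontal lattice $L_i$. Such a cusp has type B if the sum of $\xi$ over the cycle is odd, and type A otherwise. The cusps over $G$ and $G'$ have type A.
\end{proposition}

\begin{proof}
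Every finite subgroup of $W$ is conjugate into one generated by commuting generators. The maximal sets of these are
\begin{gather*}
\{y_j,y_k,x_i,x_i'\},\quad\{y_0,y_1,y_2\},\quad\{y_k,x_i,x_j\},\quad\{y_k,x_i',x_j'\},\\
\{t,x_0,x_1,x_2\},\quad\{t,x_0',x_1',x_2'\},\quad\{t,x_i,x_i'\}.
\end{gather*}
A nonempty product of distinct members of one set changes $v$ if it involves $t$, and changes $(e,n)$ if it does not. So $\Gamma$ is torsion-free. Every generator changes the sign of $e_0e_1e_2$, so $\Gamma$ preserves orientation. Its index is $16|V|$.

Cusps correspond to orbits of the cusp groups. The horizontal part of $G_i$ acts transitively on $(e_j,e_k,n)$ with kernel $L_i$, and fixes $v$ and $e_i$. If $e_i=1$, then $y_it$ preserves $e_i$ and sends $v$ to $\overline{T_iv}$. So the orbits correspond to $i$-cycles. For a cycle of length $\ell$ the stabilizer is generated by $L_i$ and an element $\gamma=(y_it)^\ell\beta$, where $\beta$ is horizontal of bounded word length. Let $n_j,n_k,n_j',n_k'$ count the letters $x_j,x_k,x_j',x_k'$ in $\beta$. Modulo 2,
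\[
n_j+n_j'=n_k+n_k'=\ell,\qquad n_j'+n_k'=\ell+\textstyle\sum\xi .
\]
Hence $n_j+n_k'=n_k+n_j'=\sum\xi$. So $\beta$ is a half-turn if $\sum\xi$ is odd and a translation otherwise.

Finally, an element of $G$ or $G'$ that preserves $e$ is a translation.
\end{proof}

All cusps over $G_1$ and $G_2$ thus have type B. For a cusp of type A over $G_0$ we take the element $\gamma$ as slope.

To choose the remaining slopes, fix a vertex $\nu$ of the graph. Let $J_\nu\subset\Z^3$ be the lattice of exponents for which $T_0^{l_0}T_1^{l_1}T_2^{l_2}$ fixes the half-edges at $\nu$. Over $\nu$ there are two orbits of $G$, one for each $n$, and both have stabilizer $J_\nu$ in the basis $y_ix_i$. There are one or two orbits of $G'$. Their stabilizer, in the basis $y_ix_i'$, consists of the vectors of $J_\nu$ with even coordinate sum. Extend $b_1=(0,1,-1)$ to a basis $b_1,b_2,b_3$ of $J_\nu$ that depends only on the valence of $\nu$. Use the slopes
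\[
b_1+(2m+1)b_2\ \text{ and }\ b_3+2mb_2\ \text{ over }G,\qquad b_1+2mb_2\ \text{ over }G'.
\]
They are primitive and long, and together they generate $J_\nu$.

\begin{proposition}\label{group}
With these slopes the sequence $M_m$ is admissible, and $\pi_1X_m\cong\pi$.
\end{proposition}

\begin{proof}
Lift the horoballs from the orbifold $\mathbf H^4/W$. The degree of the cover and the lengths of all $i$-cycles are proportional to $m$, and only two lattices $J_\nu$ occur. This gives admissibility.

Let $N$ be the normal closure of $L_1\cup L_2$ in $W$. It acts trivially on the triples. Every conjugate of $L_1$ or $L_2$ lies in a cusp group of type B, so $N$ dies in $\pi_1X_m$. In $W/N$ we have $x_0x_0'=x_1x_1'=x_2x_2'$; call this involution $\zeta$. Since $x_ix_i'$ commutes with $t,x_i,x_i',y_j,y_k$, the element $\zeta$ is central. It follows that
\[
W/N=W'\times\langle\zeta\rangle,
\]
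where $W'$ is the right-angled Coxeter group generated by $t$ and the $x_i,y_i$. In particular $L_0\subset N$. As $\zeta$ changes only $n$, projection identifies $\Gamma/N$ with the stabilizer in $W'$ of a pair $(v,e)$.

This stabilizer is the fundamental group of a 2-complex. Its vertices are the pairs $(v,e)$, with an edge for each orbit of a generator and a square for each orbit of two commuting generators. The cells of types $x_i,y_i$ over a vertex $\nu$ form the 2-skeleton of a 3-torus with fundamental group $J_\nu$. The slopes over $G$ and $G'$ kill exactly these groups, so we may collapse each such subcomplex to a point. Over each edge of the graph there remain eight $t$-edges, which the squares of types $\{t,x_i\}$ identify. The group obtained so far is therefore the fundamental group of the graph.

By Proposition~\ref{vk}, each cusp over $G_i$ now kills its element $\gamma$, which runs along the corresponding $i$-cycle. The $0$-cycles give $\pi_1\Sigma$, and the other cycles give $\pi$.
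\end{proof}

\section{Einstein metrics on the orbifolds}\label{orbifold}

From now on $M_m$ is any admissible sequence and $m$ is large. Write each cusp in the form \eqref{bh} with $U=r^2$, where the slope is the translation by $4\pi/3$ in $\theta$. The boundary of $\overline M_m$ is then a level $r=R$, with $R$ comparable to $m$. Replace $U$ by a function that equals $r^2-r^{-1}$ for $r\le R/2$ and $r^2$ for $r\ge R$, using a fixed cutoff function of $r/R$. As in \cite{And1}, this gives a metric $\hat g$ on $Z_m$. The tensor $E(\hat g)$ is $O(m^{-3})$ with all derivatives, and its support has volume $O(m)$.

Local norms are taken on \emph{local covers}, that is, in $\mathbf H^4$ or in the cover $D^2\times\R^2$ of a filled piece. There $\hat g$ has uniformly bounded geometry. The flat cross-sections $\R^3/\pi_1$, scaled to $r=1$, have systole at least $c/m$. So a ball of fixed small radius in a local cover projects to $Z_m$ with multiplicity at most $Cm^3$.

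\begin{proposition}\label{orb}
There is a metric $g_m$ on $Z_m$ with $E(g_m)=0$ and the following properties.
\begin{enumerate}
\item For every $k$, $g_m-\hat g=O(m^{-1})$ in $C^k$.
\item For $g_m$ we have $\cE(h)\ge c\|h\|^2$ for all $h$.
\item At a singular point choose either orientation, and let $\omega^0$ be the normalized self-dual part of the tangent plane to the core. Then $\cR\omega^0=O(m^{-N})$ for every $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first prove (2) for $\hat g$. Let $\phi=r^{-3}$ on the filled pieces and $\phi=0$ elsewhere. In this paragraph we omit errors $O(m^{-3})\int|h|^2$. On pure traces $\cP=\nabla^*\nabla+6$. For trace-free $h$, Koiso's Weitzenb\"ock formula \cite[Ch.~12]{Besse} gives $\int|\nabla h|^2\ge\int3|h|^2+\langle\mathring Rh,h\rangle$. By the curvatures listed after \eqref{bh}, the largest eigenvalue of $\mathring R$ on trace-free tensors is $1+2\phi$. Hence
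\[
\cE(h)\ge2\int(1-\phi)|h|^2,\qquad \cE(h)\ge\int|\nabla h|^2-C|h|^2 .
\]
The function $1-\phi$ vanishes only on the cores. Rellich's lemma on the normal discs gives, for each $\epsilon>0$,
\[
\int|h|^2\le\epsilon\int|\nabla h|^2+C_\epsilon\int(1-\phi)|h|^2 .
\]
The three inequalities imply (2) for $\hat g$.

By this, the multiplicity bound and Schauder estimates, $\cP^{-1}$ is uniformly bounded from the norm $\|f\|_{C^\alpha}+m^{3/2}\|f\|_{L^2}$ to the norm $\|h\|_{C^{2,\alpha}}+m^{3/2}\|h\|$. In the first norm $E(\hat g)=O(m^{-1})$. Every term of $Q(h)$ has a factor $h$ or $\nabla h$, so $Q$ satisfies the usual quadratic Lipschitz estimate in these norms. By \eqref{expand} and the contraction principle, $\Phi(\hat g+h)=0$ has a solution of norm $O(m^{-1})$. Put $g_m=\hat g+h$. Its Ricci curvature is negative, so \eqref{bianchi} gives $Y=0$ and $E(g_m)=0$. Elliptic regularity gives (1), and (2) passes from $\hat g$ to $g_m$.

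For (3), lift to $D^2\times\R^2$. The coefficients of $g_m$ have bounded derivatives of all orders and are periodic in $w$ under a lattice of mesh $O(1/m)$. A periodic function differs from its mean by at most a constant times the mesh times its gradient, and its derivatives have mean zero. By iteration, $g_m$ differs from its average $\bar g$ over $w$ by $O(m^{-N})$ in every $C^k$.

The metric $\bar g$ is invariant under translations in $w$ and under the point reflection at every point of the core. The second fundamental form of the core is a 3-tensor, so the reflections force it to vanish. By translation invariance the core and its normal bundle are flat. The equations of Gauss, Codazzi and Ricci show that the curvature operator of $\bar g$ annihilates the tangent plane of the core. So that of $g_m$ does too, up to $O(m^{-N})$. Since $g_m$ is Einstein, its curvature operator preserves $\Lambda^\pm$, and (3) follows.
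\end{proof}

\section{Gluing in the Eguchi--Hanson metrics}\label{gluing}

Let $d$ be a small constant multiple of $1/m$, such that the lifted singular points are at least $10d$ apart, and put
\[
\eps=d^3 .
\]
At each singular point $p$ we use parameters $\kappa_p$, in a fixed compact interval of positive numbers, and $\tau_p=(\tau_{p2},\tau_{p3})$ with $|\tau_p|\le K$. Constants $C$ will not depend on $K$ unless we say so, provided that $m$ is large in terms of $K$.

Choose normal coordinates $x=(z,w)\in\C^2$ for $g_m$ at $p$, oriented according to the sign of $p$, with the $w$-plane tangent to the core. Rotate them slightly, continuously in $\tau_p$, so that the first self-dual coordinate form points along $\omega^0-\frac23\eps^2(\tau_{p2}\omega_2+\tau_{p3}\omega_3)$. By Proposition~\ref{orb}, the matrix $\cR^m(p)$ of $g_m$ in the coordinate frame tends to $\mathrm{diag}(0,-\frac32,-\frac32)$, and
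\begin{equation}\label{tilt}
\cR^m_{11}(p)=o(\eps^2),\qquad \cR^m_{1j}(p)=\eps^2(\tau_{pj}+o(1))\quad(j=2,3).
\end{equation}
Blow up in these coordinates. Cutting off the rotations identifies the resulting manifolds with $X_m$, continuously in the parameters.

Fix a cutoff function $\chi$ that equals 1 on $[0,1]$ and 0 on $[2,\infty)$. Put $a_p=\kappa_p\eps$. Let $g_p$ be the K\"ahler metric with potential $|x|^2+\chi(|x|/d)(\varphi_{a_p}-|x|^2)$, so that $g_p=\delta+a_p^4H^\chi+O(\eps^8|x|^{-8})$, where $H^\chi=H$ for $|x|\le d$. Define
\[
g_0=g_p+\big(1-\chi(|x|/\eps)\big)(g_m-\delta)\quad\text{for }|x|\le3d,
\]
and $g_0=g_m$ elsewhere.

Let $\rho$ be the $g_m$-distance to the singular set, truncated below at $\eps$ and above at 1. Put
\[
\rho_1=\min(\rho,d),\qquad\rho_2=\min(\rho,d^2).
\]
Every point has a ball of radius $c\rho$, taken in a local cover if $\rho\ge d$, that has bounded geometry after rescaling by $1/\rho$. Its multiplicity is at most $C(\rho/\rho_1)^4$: it is $O(\rho^2/d^2)$ near a core of type B when $\rho\ge d$, and $O(m^3)$ everywhere. Write $|f|_k=\sum_{j\le k}\rho^j|\nabla^jf|$, and $|f|_{k,\alpha}$ for the scaled H\"older norm on that ball. We have $|\Rm|_k\le C(1+\eps^4\rho^{-6})$, which is bounded for $\rho\ge d^2$.

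For every tensor $v$,
\begin{equation}\label{hardy}
\int_{\rho\le t}\rho^{-2}|v|^2\le C(1+t^2d^{-4})\|v\|^2\quad(\eps\le t\le d),\qquad \int\rho^{-2}|v|^2\le Cd^{-2}\|v\|^2 .
\end{equation}
To see this, let $\bar v\le Cd^{-2}\|v\|$ be the mean of $|v|$ on the annulus $d\le|x|\le2d$. Apply Hardy's inequality to $\chi(|x|/d)(|v|-\bar v)$ and Poincar\'e's inequality on the annulus.

If $\nabla^*\nabla v+\Rm*v=f$, then
\begin{equation}\label{local}
\sup\big(\rho_2|v|+\rho_1^2|\nabla v|_{k+1,\alpha}\big)\le C\big(\|v\|+\sup\rho_1^2\rho\,|f|_{k,\alpha}\big).
\end{equation}
Indeed, normalize the bracket on the right to be 1. By \eqref{hardy} and the multiplicity bound, the root mean squares of $v$ and $\nabla v$ on one of our balls are at most $C/\rho_2$ and $C/\rho_1^2$. Schauder estimates give $|v|_{k+2,\alpha}\le C/\rho_2$, which proves \eqref{local} where $\rho\le d^2$. Where $\rho\ge d^2$ the curvature is bounded. There we subtract from $v$ its mean in normal coordinates. This changes $f$ by $O(d^{-2})$ and $\nabla v$ by $O(\rho d^{-2})$, which the weights allow. The Poincar\'e and Schauder inequalities then give the bound on $\nabla v$.

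We use the norms
\[
\|h\|_*=\|h\|+\sup\big(\rho_2|h|+\rho_1^2|\nabla h|_{1,\alpha}\big),\qquad
\|f\|_{**}=\|f\|_{H^{-1}}+\sup\rho_1^2\rho\,|f|_{0,\alpha}.
\]
Choose functions $\psi_1,\psi_2$ of $\log\rho/\log d$ with $\psi_1^2+\psi_2^2=1$, such that $\psi_1=1$ for $\rho\le d^{5/2}$ and $\psi_1=0$ for $\rho\ge d^2$. Let $\sigma_{pj}=\psi_1o_j$ near $p$, extended by zero.

\begin{proposition}\label{linear}
For every $f$ there are unique numbers $\mu_{pj}$ and a unique tensor $h$, $L^2$-orthogonal to all $\sigma_{pj}$, with $\cP h=f+2\sum\mu_{pj}\sigma_{pj}$. They satisfy $\|h\|_*+\eps^3|\mu|\le C\|f\|_{**}$.
\end{proposition}

\begin{proof}
Let $h$ be orthogonal to the $\sigma_{pj}$. We have $|\nabla\psi_i|\le C/(\rho|\log d|)$, so \eqref{hardy} with $t=d^2$ gives
\[
\cE(h)=\cE(\psi_1h)+\cE(\psi_2h)-o(1)\|h\|^2 .
\]
On the support of $\psi_1$ we have $|g_0-g_{a_p}|_2\le Cd^4$. Thus the Eguchi--Hanson products of $\psi_1h$ with the $o_j$ are $O(d^4\eps^3\|h\|)$. Also $\|\psi_1h\|_{L^2}\le Cd^2\|h\|$. So \eqref{ehgap} gives $\cE(\psi_1h)\ge c\|\psi_1h\|^2-o(1)\|h\|^2$.

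On the support of $\psi_2$ we have $|g_0-g_m|_2\le C\eps^4\rho^{-4}\le Cd^2$, and $g_0=g_m$ for $|x|\ge2d$. By \eqref{hardy} on dyadic shells, replacing $g_0$ by $g_m$ changes $\cE(\psi_2h)$ by $O(d^2)\|h\|^2$. Proposition~\ref{orb}(2) now gives $\cE(h)\ge c\|h\|^2$.

The form $\cE$ is bounded on $H^1$ by \eqref{hardy}. The Lax--Milgram theorem therefore gives $h$ and $\mu$, with $\|h\|\le C\|f\|_{H^{-1}}$. The $\sigma_{pj}$ are nearly orthogonal, with $L^2$ norm comparable to $\eps^2$ and $H^1$ norm at most $C\eps$. Pairing the equation with them gives $|\mu|\le C\eps^{-3}\|f\|_{H^{-1}}$. Since $|\sigma_{pj}|_k\le C\eps^4\rho^{-4}$, the estimate \eqref{local} finishes the proof.
\end{proof}

\begin{proposition}\label{nonlinear}
There are a metric $g=g_0+h$ and numbers $\mu_{pj}$, depending continuously on $(\kappa,\tau)$, with $\Phi(g)=\sum\mu_{pj}\sigma_{pj}$ and, for every $k$,
\begin{gather}
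\|h\|+\sup\big(\rho_2|h|+\rho_1^2|\nabla h|_k\big)\le C\eps^3,\label{hest}\\
\sup\big(\rho_2|Y|+\rho_1^2|\nabla Y|_k\big)\le C|\mu|\eps^2.\label{yest}
\end{gather}
In particular, $g$ is Einstein if $\mu=0$.
\end{proposition}

\begin{proof}
The tensor $E(g_0)$ is supported in the sets $|x|\le2d$. The linearized Ricci tensor of a K\"ahler deformation of $\delta$ is $-\frac12\Delta$ of the deformation. The cross terms between $g_m-\delta=O(\rho^2)$ and $g_p-\delta=O(\eps^4\rho^{-4})$ are $O(\eps^4\rho^{-4})$. Hence
\begin{equation}\label{error}
E(g_0)=-\tfrac12a_p^4\,\Delta_\delta H^\chi+E',\qquad |E'|_k\le C\eps^4\rho^{-4}.
\end{equation}
The first term is supported in $d\le|x|\le2d$ and is $O(\eps^4d^{-6})=O(\eps^3d^{-3})$. So $|E(g_0)|_k\le C\eps^3\rho^{-3}$.

Next we bound the $H^{-1}$ norm. By \eqref{hardy}, the part of $E'$ on a dyadic shell of radius $t$ contributes at most $C\eps^4(t^{-1}+d^{-2})$, and the sum is $O(\eps^3)$. The integral of $\Delta_\delta H^\chi$ over the annulus is the flux of $H$ through a sphere, which is zero by homogeneity. So we may subtract a constant from the test tensor, and Poincar\'e's inequality bounds the contribution of the first term by $C\eps^4d^{-6}\cdot d^3\le C\eps^3$. (Replacing $g_0$ by $\delta$ in the pairing makes an error of the same size as $E'$.) Thus $\|E(g_0)\|_{**}\le C\eps^3$.

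For the nonlinear terms, note that $|h|\le\|h\|_*/\eps$. So the weighted supremum of $Q(h)$ is at most $C\eps^{-1}\|h\|_*^2$. Also $|Q(h)|\le C\eps^{-2}\|h\|_*(|\nabla h|+\rho^{-1}|h|)$, so $\|Q(h)\|_{L^2}\le C\eps^{-2}d^{-1}\|h\|_*^2$ by \eqref{hardy}. The same estimates for differences give
\[
\|Q(h)-Q(h')\|_{**}\le C\eps^{-2}d^{-1}\big(\|h\|_*+\|h'\|_*\big)\|h-h'\|_* ,
\]
and likewise $\|E(g_0)*h\|_{**}\le C\eps d^{-1}\|h\|_*$. On a ball $\|h\|_*\le C\eps^3$ the Lipschitz constants are $O(d^2)$. Proposition~\ref{linear} and the contraction principle give $h$ and $\mu$, continuously in the parameters. Schauder estimates give the higher derivatives in \eqref{hest}.

It follows that $g$ obeys the same geometric bounds as $g_0$, and that $|E(g)|\le C\eps^2\rho^{-2}$. Pair \eqref{bianchi} with $Y$. By \eqref{hardy},
\[
\|Y\|^2\le C\eps^2d^{-2}\|Y\|^2+C|\mu|\eps^2\|Y\| ,
\]
so $\|Y\|\le C|\mu|\eps^2$. Now \eqref{local}, applied to \eqref{bianchi}, gives \eqref{yest}.
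\end{proof}

\section{Balancing the obstructions}\label{obstruction}

To prove that $X_m$ is Einstein for all large $m$, we may pass to subsequences freely. So assume that the number of components of type B is constant. Assume also that in each of them the lifted singular points, after rescaling by $1/d$, converge to a square lattice in $\{0\}\times\R^2\subset\R^4$. Put
\[
\lambda_p(\kappa)=8\sum_q\kappa_q^4\,|p-q|^{-6},
\]
where $q$ runs over the points of this lattice whose sign is opposite to that of $p$.

\begin{proposition}\label{reduced}
There are a universal constant $c_1\ne0$ and a constant $C_1$ independent of $K$ such that, uniformly in the parameters,
\[
c_1\eps^{-2}\mu_{p1}=\lambda_p(\kappa)-\tfrac98\kappa_p^2+o(1),\qquad
\big|c_1\eps^{-2}(\mu_{p2},\mu_{p3})-\tau_p\big|\le C_1+o(1).
\]
\end{proposition}

\begin{proof}
Put $\eta=\eps^2+|\mu|$. It is enough to consider subsequences along which the parameters converge, $\eps^2/\eta\to\vartheta$ and $\mu/\eta\to\bar\mu$. We will show that
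\begin{equation}\label{goal}
c_1\bar\mu_{p1}=\vartheta\big(\lambda_p-\tfrac98\kappa_p^2\big),\qquad
\big|c_1(\bar\mu_{p2},\bar\mu_{p3})-\vartheta\tau_p\big|\le C_1\vartheta .
\end{equation}
Since $\vartheta+|\bar\mu|=1$, this forces $\vartheta>0$ and proves the proposition. Fix $p$, use its orientation, and let $N_p=\{|x|\le d\}$.

\smallskip\noindent\emph{Step 1: an equation for the curvature.}
On $N_p$, project the parallel Eguchi--Hanson frame to $\Lambda^+$ of $g$ and orthonormalize it. Let $A$ and $\cR$ be the resulting matrices. Define $A^m$ and $\cR^m$ for $g_m$ in the same way, starting from the Euclidean frame. By \eqref{hest}, $|g-g_{a_p}|_k\le C\rho^2$. The connection of $g_{a_p}$ is trivial in its frame, so
\[
|A|_k\le C\rho,\qquad|\cR|_k\le C .
\]
For $\rho\ge2\eps$ we have $g=\delta+(g_{a_p}-\delta)+(g_m-\delta)+h$. The term $g_{a_p}-\delta$ enters $A$ only through its products with the last two. With \eqref{hest} this gives
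\[
|g-g_m|_k\le C(\eps/\rho)^3,\qquad|A-A^m|_k\le C\rho\,(\eps/\rho)^3 .
\]
The matrix $\cR^m$ is an even function of $x$. Put
\[
\tilde\cR=\cR^m(p)+\big(1-\chi(|x|/\eps)\big)\big(\cR^m-\cR^m(p)\big),\qquad D=\cR-\tilde\cR .
\]
Then $|D|_k\le C(\eps/\rho)^3$. Subtract equation \eqref{weitz} for $g_m$, in which $B=0$, from the same equation for $g$; where $\rho\le2\eps$, simply use that all terms other than $\Delta D$ and $\mathcal DB$ are bounded. We get
\begin{equation}\label{Deq}
|\Delta D-\mathcal DB|\le C(\eps/\rho)^3 .
\end{equation}
Since $E(g)=\sum\mu_{pj}\sigma_{pj}+\frac12\mathcal L_Yg$, \eqref{yest} gives $|B|_k\le C|\mu|\eps^2\rho^{-2}$. Hence
\begin{equation}\label{Dest}
|\Delta D|\le C\eta\,\eps\rho^{-3}.
\end{equation}
Inequality \eqref{barrier} holds for $g$ up to a factor $\frac12$, and $u$ is comparable to $\rho^2$. So a multiple of $\eta\eps u^{-1/2}$ is a barrier for \eqref{Dest}. On $\partial N_p$ we have $|D|\le C(\eps/d)^3\le C\eps^2$. The maximum principle gives
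\begin{equation}\label{Dbound}
|D|\le C\eps^2+C\eta\,\eps/\rho\quad\text{on }N_p .
\end{equation}

\smallskip\noindent\emph{Step 2: the limit at scale $d$.}
Lift to $D^2\times\R^2$ and rescale the coordinates by $1/d$, so that $g_m$ tends to the flat metric. Note that $\eps^4d^{-4}=d^8=\eps^3d^{-1}$. By \eqref{hest}, the coefficients of $d^{-8}h$ converge modulo constants, smoothly away from the lattice, to a periodic tensor $h_\infty$. Its gradient is square integrable on $\R^2\times T^2$.

Before rescaling, at distances comparable to $d$, we have $|h|+|\nabla h|=O(d^7)$ and $|\nabla^2h|=O(d^6)$, and the $\sigma_{qj}$ vanish. So \eqref{expand} and \eqref{error} show that $h_\infty+\sum_q\kappa_q^4H_q^\chi$ is harmonic away from the lattice. Here the subscript $q$ means that the tensor is centered at $q$, in the complex structure used at $q$.

The series $\sum_q\kappa_q^4H_q$ converges, and its gradient is $O(|z|^{-3})$ at infinity. The difference
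\[
h_\infty+\sum_q\kappa_q^4\big(H^\chi_q-H_q\big)
\]
is harmonic off the lattice and has finite energy on $\R^2\times T^2$. Its singularities are therefore removable, and it is constant. Thus $d^{-8}(g-g_m)$ converges modulo constants to $\sum_q\kappa_q^4H_q$. Since $d^6=\eps^2$, it follows that on the punctured ball about $p$
\[
\eps^{-2}D\longrightarrow\sum_q\kappa_q^4\,\cR'(H_q),
\]
where $\cR'$ is the linearization of $\cR$ at the flat metric.

If $q$ has the same sign as $p$, including $q=p$, then $\cR'(H_q)=0$. Suppose that $q$ has the opposite sign. The core plane is a complex line through $q$, so its linearized sectional curvature at $p$ is $4|p-q|^{-6}$. For a Ricci-flat metric a sectional curvature is the average of the corresponding diagonal entries of the self-dual and anti-self-dual blocks. The anti-self-dual block of $H_q$ vanishes, so $\cR'(H_q)_{11}=8|p-q|^{-6}$ at $p$.

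Hence, for fixed small $t$, we have $D_{11}=\eps^2(\lambda_p+O(t)+o(1))$ on the sphere $|x|=td$. The barrier gives
\begin{equation}\label{match}
|D_{11}-\eps^2\lambda_p|\le C\eta\,\eps/\rho+\eps^2(Ct+o(1))\quad\text{for }|x|\le td .
\end{equation}

\smallskip\noindent\emph{Step 3: the limit at scale $\eps$.}
Now rescale by $1/\eps$, so that $g$ tends to the Eguchi--Hanson metric with parameter $\kappa_p$. By \eqref{yest}, the rescaled field $Y/\eta$ converges to a field that decays at infinity. The $o_j$ are trace-free and divergence-free, so by \eqref{bianchi} the limit is annihilated by $\nabla^*\nabla$. It is therefore zero. Thus $B_j/\eta$ tends to a universal nonzero multiple of $\bar\mu_{pj}\Omega$. Since $d\Omega=0$, we get $\eps^2\mathcal DB/\eta\to0$ locally uniformly.

By \eqref{Dest} and \eqref{Dbound}, $D/\eta$ converges locally in $C^1$ to a matrix $D_\infty$ with $\limsup|D_\infty|\le C\vartheta$ at infinity. By \eqref{Deq}, $|\Delta D_\infty|\le C\vartheta u^{-3/2}$. The barrier gives $|D_\infty|\le C\vartheta$ everywhere. With \eqref{tilt}, this shows that on $S$
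\begin{equation}\label{off}
\big|\lim\cR_{1j}/\eta-\vartheta\tau_{pj}\big|\le C\vartheta\qquad(j=2,3).
\end{equation}

For the $(1,1)$ entry we need the exact limit $F=\lim\cR_{11}/\eta$. On compact sets of the rescaled space, $\cR-\cR^m(p)$ and $\eps\nabla\cR$ are $O(\eta)$, and $A=O(\eps)$. The entry $[\dv A,\cR]_{11}$ involves only $\cR_{12}$ and $\cR_{13}$, which are $O(\eta)$. (These constants may depend on $K$.) So the three commutators in \eqref{weitz} have $(1,1)$ entries $O(\eta)$. By \eqref{nine}, $\mathcal Q(\cR)_{11}=9+o(1)+O(\eta)$. Multiplying \eqref{weitz} by $\eps^2/\eta$ gives
\[
\Delta F=-9\vartheta .
\]
By \eqref{taylor}, \eqref{tilt}, Proposition~\ref{orb}(1) and \eqref{match} with $t\to0$,
\[
F=\vartheta\big(\lambda_p-\tfrac94|z|^2\big)+O(|x|^{-1})\quad\text{at infinity}.
\]
Let $\bar F$ be the average of $F$ over the isometric action of $U(2)$. The average of $|z|^2$ is $\frac12|x|^2$, and $u=|x|^2+O(|x|^{-2})$. Since $\Delta u=8$, the function $\bar F-\vartheta(\lambda_p-\frac98u)$ is harmonic and decays, so it vanishes. On $S$ we have $u=\kappa_p^2$. Therefore
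\begin{equation}\label{diag}
\text{the mean of $F$ over $S$ is }\ \vartheta\big(\lambda_p-\tfrac98\kappa_p^2\big).
\end{equation}

\smallskip\noindent\emph{Step 4: integration over $S$.}
We return to the original scale, where $S$ has area comparable to $\eps^2$. Pulled back to $S$, the forms $\omega_2,\omega_3$ of our frame are $O(\eps^2)$, while $\cR_{i1}$ and $B_i$ are $O(\eta)$ and $A_i=O(\eps)$. By \eqref{structure}, $dA_i=O(\eta)$ on $S$. As $S$ is a sphere, $A_j=df+\beta$ on $S$, with $f=O(\eps^2)$ and $\beta=O(\eps\eta)$. By Stokes' theorem
\[
\int_S\big(dA_i+A_j\wedge A_k\big)=-\int_Sf\,dA_k+\int_S\beta\wedge A_k=O(\eps^4\eta).
\]
Now integrate \eqref{structure} over $S$ and divide by $\eta\int_S\omega_1$. The term $B_i$ contributes a universal nonzero multiple of $\bar\mu_{pi}$ in the limit, because $\int_S\Omega=2\int_S\omega_1$. The terms $\cR_{i2}\omega_2+\cR_{i3}\omega_3$ contribute $0$ if $i=1$, and at most $C\vartheta$ otherwise. The term $\cR_{i1}\omega_1$ is given by \eqref{diag} and \eqref{off}. This is \eqref{goal}.
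\end{proof}

\begin{theorem}\label{filling}
If $M_m$ is an admissible sequence, then $X_m$ has a metric with $\Ric=-3g$ for all large $m$.
\end{theorem}

\begin{proof}
Consider the four singular points of one piece. Each point $p$ has two neighbors $q,q'$ of the opposite sign. Since the lattice is square, $\lambda_p=8\mathsf s(\kappa_q^4+\kappa_{q'}^4)$, where $\mathsf s>0$ is the sum of $|p-q|^{-6}$ over the lifts of $q$. The functions $\lambda_p-\frac98\kappa_p^2$ all vanish when every $\kappa_p^2$ equals $9/(128\,\mathsf s)$. There their Jacobian in the variables $\kappa_p^2$ is $\frac98(\mathsf N-I)$, where $\mathsf N$ is the adjacency matrix of a 4-cycle. The eigenvalues of $\mathsf N$ are $2,0,0,-2$, so the zero is nondegenerate.

Let $\kappa$ range over a small closed ball about this zero, for all pieces at once, and take $K>2C_1$. By Proposition~\ref{reduced}, for large $m$ the straight-line homotopy from $c_1\eps^{-2}\mu$ to the map
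\[
(\kappa,\tau)\mapsto\big(\lambda_p-\tfrac98\kappa_p^2,\ \tau_p\big)_p
\]
has no zero on the boundary of the parameter set. The latter map has degree $\pm1$. So $\mu=0$ for some value of the parameters, and Proposition~\ref{nonlinear} gives the metric.
\end{proof}

\section{Examples of Einstein manifolds with prescribed fundamental group}

\begin{theorem}\label{main}
Every finitely presented group is the fundamental group of a closed, oriented, smooth 4-manifold that has an Einstein metric of negative scalar curvature. For each group there are such manifolds with arbitrarily large Euler characteristic.
\end{theorem}

\begin{remark}
Theorem~\ref{main} prescribes the fundamental group only. We have not determined the diffeomorphism types of the manifolds, and we make no claim about dimension 6 or about odd dimensions.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{main}]
Given the group $\pi$, let $M_m$ be the sequence of \S\ref{covers}. By Proposition~\ref{group} it is admissible and $\pi_1X_m\cong\pi$. By Theorem~\ref{filling}, $X_m$ is Einstein with negative scalar curvature for all large $m$. By Propositions~\ref{vk} and~\ref{cusps}, $\chi(X_m)\ge|V|$, which tends to infinity with $m$.
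\end{proof}

We end with two consequences.

\begin{example}
There are closed Einstein 4-manifolds whose fundamental group is $\Z$, or any free group of finite rank, or any finite group. Taking a finitely presented group with unsolvable word problem gives a closed Einstein 4-manifold in which no algorithm decides whether a loop is contractible. Taking Higman's infinite group without nontrivial finite quotients gives one that has infinite fundamental group but no nontrivial connected finite cover.
\end{example}

\begin{example}\label{higher}
For $k\ge2$, a smooth hypersurface of degree $k+3$ in $\C P^{k+1}$ is simply connected and has ample canonical bundle. By the theorem of Aubin and Yau (see \cite{Besse}) it has a metric with $\Ric=-3g$. Its product with $X_m$ is Einstein. So in every even dimension $2k+4\ge8$, every finitely presented group is the fundamental group of a closed Einstein manifold.
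\end{example}

\end{document}
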